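\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{amssymb}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\MS}{\mathit{MString}}
\newcommand{\BS}{\mathit{BString}}
\newcommand{\tmf}{\mathit{tmf}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LG}{\Lambda_{\G}}
\newcommand{\wG}{\widehat\Gamma}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title[Congruence subgroups as mapping class groups]{Every congruence subgroup is the mapping class group of a simply connected manifold}
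\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every congruence subgroup of a linear algebraic group over $\Q$, and hence every finite group, is the group of isotopy classes of diffeomorphisms of infinitely many closed simply connected smooth $12$-manifolds. This gives a converse to Sullivan's arithmeticity theorem. It also produces infinitely many such manifolds with connected diffeomorphism group.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The subject of this paper is the mapping class group $\pi_0\Diff(M)$ of a closed simply connected smooth manifold $M$, and the question of which groups arise in this way. This is the counterpart for manifolds of Kahn's realizability problem \cite{Kahn}, which asks the same about groups of self-homotopy equivalences. Costoya and Viruel \cite{CV} realized every finite group by a rational elliptic space, which can be taken to be the rationalization of a manifold. Arbitrary groups have since been treated by means of infinite complexes \cite{BYL,Ben}. These constructions use localized spaces, and do not determine the symmetries of a manifold itself.

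The general constraint on mapping class groups is due to Sullivan \cite[Theorem 13.3]{Su}. In dimensions at least $6$ they are arithmetic groups, up to passing to subgroups of finite index and to quotients by finite normal subgroups; see \cite{KRW} for a discussion. Exact computations are known for particular families, such as highly connected manifolds \cite{Kr79}. When a fundamental group is allowed, hyperbolic geometry realizes every finite group as an isometry group \cite{BL}. We know of no comparable realization theorem for simply connected manifolds, even for finite groups.

Let $\mathbf G\subset\GL_N$ be a linear algebraic group over $\Q$. A subgroup of $\mathbf G(\Q)$ is a congruence subgroup if it contains with finite index the kernel of $\mathbf G(\Z)\to\GL_N(\Z/\ell)$, for some $\ell\geq1$. This notion does not depend on the embedding. Our main result is the following.

\begin{theorem}\label{main}
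Every congruence subgroup $\Gamma$ of a linear algebraic group over $\Q$ is isomorphic to $\pi_0\Diff(M)$ for infinitely many (non homotopy equivalent) closed simply connected smooth manifolds $M$ of dimension $12$.
\end{theorem}

Here $\Diff(M)$ consists of all diffeomorphisms, with no condition on orientations. We encode the group in the multiplication of an algebra, and the algebra in the cup product of $M$. The statement that we actually prove is this one.

\begin{theorem}\label{thmalgebra}
Let $A$ be a finite-dimensional $\Q$-algebra, not necessarily associative, and let $\Gamma$ be a congruence subgroup of the algebraic group $\Aut(A)$. There are closed simply connected smooth $12$-manifolds $M$ of arbitrarily large signature with $\pi_0\Diff(M)\cong\Gamma$. Their cohomology is torsion-free and concentrated in even degrees, and $\pi_0\Diff(M)$ acts faithfully on it.
\end{theorem}

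Theorem \ref{main} follows from Theorem \ref{thmalgebra} and a result of Gordeev and Popov \cite[Theorem 1]{GP}.

\begin{theorem}[Gordeev--Popov, 2003]
Every linear algebraic group over $\Q$ is $\Q$-isomorphic to $\Aut(A)$ for some finite-dimensional $\Q$-algebra $A$.
\end{theorem}

There are two obstacles to an exact realization. The first is the group of diffeomorphisms acting trivially on cohomology, which is usually not trivial. Following Kreck's modified surgery \cite{Kr99}, we study it through the bordism classes of mapping tori. The closest earlier use of this idea that we know is the work of Kreck and Su \cite{KS} on Torelli groups in dimensions $6$ and $8$. We choose the normal bundle so that the whole bordism group in question vanishes. The second obstacle is that an evenly graded cohomology ring has the automorphism $(-1)^i$ in degree $2i$, which preserves the Pontryagin classes. We prevent it from being induced by a diffeomorphism with the help of the element $\beta_1$ of order $3$ in the tenth stable stem.

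Finite groups are algebraic, so we obtain the smooth analogue of the theorem of Costoya and Viruel, in a single dimension.

\begin{corollary}
Every finite group is the mapping class group of infinitely many closed simply connected smooth $12$-manifolds. In particular, infinitely many such manifolds have a connected diffeomorphism group.
\end{corollary}

Theorem \ref{main} also applies to $\mathrm{SL}_n(\Z)$ and to every other group $\mathbf G(\Z)$. Together with Sullivan's theorem it gives the following.

\begin{corollary}
Up to subgroups of finite index and quotients by finite normal subgroups, the mapping class groups of closed simply connected smooth manifolds of dimension at least $6$ are exactly the arithmetic groups. All of them occur in dimension $12$.
\end{corollary}

In Section \ref{lattices} we construct the intersection form and the cup products of $M$. As in \cite{CV}, a graph built in the manner of Frucht \cite{Fr} is used to control a finite group. Section \ref{bordism} contains the bordism computations. In Section \ref{manifolds} we construct $M$ and compute its mapping class group.

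For arithmetic groups we refer to \cite{Bo}, and for integral symmetric bilinear forms to \cite{MH}. We write $H$ for the hyperbolic plane. A vector $v$ of a unimodular lattice is characteristic if $u\cdot u\equiv u\cdot v \pmod 2$ for all $u$. A Lagrangian is a subgroup equal to its orthogonal complement. An even unimodular lattice of signature zero is a sum of copies of $H$. Its isometry group is transitive on Lagrangians, and each Lagrangian has a complementary one. Manifolds are smooth and compact, and (co)homology is integral unless otherwise stated.

\section{From congruence subgroups to unimodular lattices}\label{lattices}

Fix $A$ and $\Gamma$ as in Theorem \ref{thmalgebra}. Choose a $\Gamma$-stable lattice $R\subset A$. After multiplying it by an integer, we may assume that $R$ is a subring. Let $\wG$ be its group of ring automorphisms. Then $\Gamma\subset\wG$, and there is $\ell\geq1$ such that $\Gamma$ contains every element of $\wG$ acting trivially on $R/\ell R$.

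\begin{definition}\label{marked}
Let $V=V_0\oplus V_1$, where $V_0$ is free on $x_1,\dots,x_{32},y_1,\dots,y_{32}$ and $V_1=R_1\oplus R_2\oplus R_1^*\oplus R_2^*$, with $R_1,R_2$ two copies of $R$. The group $\wG$ acts trivially on $V_0$ and naturally on $V_1$. Put $S=\Sym^3V$ and
$$p=\sum_{i=1}^{32}\big(a_ix_i^2+12i\,y_i^2\big),\qquad a_1=1,\quad a_2=5,\quad a_i=12i-3\ \ (i\geq3).$$
Fix a cubic form $v\in S$ in $x_1,\dots,x_{32}$; it will be specified in Section {\rm\ref{bordism}}.

A marked lattice is a unimodular lattice $\Lambda$ with a split injection of abelian groups $j\colon S\to\Lambda$ such that $j(v)$ is characteristic and
$$j(s)\cdot j(s')=\Phi(ss')$$
for some homomorphism $\Phi\colon\Sym^6V\to\Z$, called its sextic. The group $\Aut(\Lambda,j)$ consists of the pairs $(g,h)\in\GL(V)\times O(\Lambda)$ with $g(p)=p$ and $h\circ j=j\circ g$.
\end{definition}

Note that $g$ then preserves $\Phi$, and that $-1=(-1,-1)$ always belongs to $\Aut(\Lambda,j)$.

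We give weight $1$ to the $x_i$ and to $R_1^*,R_2^*$, and weight $-1$ to the $y_i$ and to $R_1,R_2$. We need three $\wG$-invariant homomorphisms $\Sym^6V\to\Z$.

Let $Q$ be the unimodular form on $V$ which pairs $x_i$ with $y_i$ and $R_i$ with $R_i^*$. Define $\Phi_0(z_1\cdots z_6)$ as the sum of the products $Q(z_a,z_b)Q(z_c,z_d)Q(z_e,z_f)$ over the fifteen partitions of $\{1,\dots,6\}$ into pairs. It vanishes on elements of nonzero weight. The form $\Phi_0(ss')$ on $S$ is nondegenerate. Indeed, over $\mathbb C$ we may replace $Q$ by a positive definite form, and then $\Phi_0$ is integration against a Gaussian measure.

Let $b_1,\dots,b_4$ be the symmetric bilinear forms on $V_1$ which pair one $R_i$ with one $R_k^*$ by evaluation and vanish on all other pairs of summands. Let $\mu$ be the symmetric trilinear form on $V_1$ with $\mu(a,b,f)=f(ab)$ for $a\in R_1$, $b\in R_2$, $f\in R_1^*$, which vanishes on all other triples of summands. For $z,z',z''\in V_1$ put
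\begin{alignat*}{2}
\Phi_1(y_1^5y_i)&=-1,&\qquad&1\leq i\leq32,\\
\Phi_1(y_i^4zz')&=b_i(z,z'),&&1\leq i\leq4,\\
\Phi_1(y_1^3zz'z'')&=\mu(z,z',z''),
\end{alignat*}
and let $\Phi_1$ vanish on all other products of a monomial in the $x_i,y_i$ with an element of $\Sym V_1$. It vanishes on elements of weight at least $-2$. Finally, let $\Phi_2$ be the coefficient of $x_1^6$.

\begin{lemma}\label{stab}
If $\Phi=n_0\Phi_0+n_1\Phi_1+n_2\Phi_2$ with $n_0n_1\neq0$, then the stabilizer of $p$ and $\Phi$ in $\GL(V)$ is $\wG\times\{\pm1\}$.
\end{lemma}
\begin{proof}
Let $g$ preserve $p$ and $\Phi$. As a quadratic form on $V^*$, the element $p$ has the annihilator of $V_0$ as its radical, so $g(V_0)=V_0$. On $V_0^*$ it is diagonal with distinct positive coefficients. Looking at the shortest vectors, then at their orthogonal complement, and so on, we see that $g$ can only change the signs of the $x_i$ and $y_i$. Since $\Phi(x_i^3y_i^3)$ and $\Phi(y_1^5y_i)$ are not zero, all these signs agree. So we may assume that $g$ is the identity on $V_0$.

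The common kernel of the linear forms $z\mapsto\Phi(x_i^3y_i^2z)$ and $z\mapsto\Phi(x_i^2y_i^3z)$ is $V_1$. Hence $g$ preserves $V_1$, and therefore also $b_1,\dots,b_4$ and $\mu$. Each of the four summands of $V_1$ is the intersection of the radicals of two of the $b_i$, so it is preserved. Invariance of the $b_i$ now shows that $g$ is induced by a single element of $\GL(R)$, and invariance of $\mu$ shows that this element lies in $\wG$.
\end{proof}

The next lemma provides the part of the lattice that is orthogonal to $S$. We use the usual gluing of root lattices \cite[Chapter 4]{CS}.

\begin{lemma}\label{graph}
Let $F$ be a finite group and let $k,n,\rho\geq1$. There are even unimodular positive definite lattices $\LG$, of arbitrarily large rank divisible by $k$, with a faithful action of $F$ such that:
\begin{enumerate}
\item every isometry of $\LG$ which fixes $\LG^F$ pointwise belongs to $F$;
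\item there is a primitive $F$-stable subgroup $X\cong\Z[F]^\rho$ on which all inner products are divisible by $2n^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\G$ be the graph with vertex set $F\times(F\sqcup\{0,\infty\})$ in which $(g,f)$, for $f\in F$, is joined to $(g,0)$ and to $(gf,\infty)$. Call the second coordinate the colour. A colour-preserving automorphism is given by permutations of $F$ with $\pi_f=\pi_0$ and $\pi_\infty(gf)=\pi_0(g)f$. So it is left translation by an element of $F$. Note also that for every edge there is a third vertex adjacent to exactly one of its ends.

Let $m\geq16$ be a multiple of $8k$ with $m>2n^2\rho$, and let $D_m\subset\Z^m$ be the lattice of vectors with even coordinate sum. The group $D_m^*/D_m$ has basis
$$s=(\tfrac12,\tfrac12,\dots,\tfrac12),\qquad t=(-\tfrac12,\tfrac12,\dots,\tfrac12).$$
We have $s\cdot s=t\cdot t=m/4\in2\Z$ and $2s\cdot t\in\Z$. Take one copy of $D_m$ for each vertex $i$, and let $\LG$ be obtained from their orthogonal sum by adjoining the vectors
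$$g_i=s_i+\sum_{i'\text{ adjacent to }i}t_{i'}.$$
These have even norms and integral inner products. They are independent modulo $\bigoplus D_m$, which has determinant $4$ per vertex, so $\LG$ is even and unimodular. The group $F$ acts by permuting the copies.

Suppose that the coset of $\sum_{i\in T}g_i$, with $T\neq\emptyset$, contains a vector of norm $2$. The cosets $s$ and $t$ have minimal norm $m/4>2$, and $s+t$ has minimal norm $1$. Hence $T$ is an edge and no third vertex is adjacent to exactly one of its ends, which is impossible. So the roots of $\LG$ are those of $\bigoplus D_m$. An isometry therefore permutes the copies of $D_m$, acting between them by signed permutations of the coordinates.

Number the colours by positive integers, and consider the $F$-invariant vector whose $i$-th component is $(2,4,\dots,2m)$ times the colour of $i$. An isometry fixing this vector is a colour-preserving permutation $\pi$ of the copies, with no change of coordinates. It must send the coset of $g_i$ to that of $g_{\pi(i)}$, so $\pi$ is an automorphism of $\G$. This proves (1).

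For (2), take $\rho$ disjoint sets of $2n^2$ coordinates. Let $X$ be spanned by their indicator vectors in the copies of colour $0$. Some coordinate is not used, so every component of a vector in $\LG\cap X_\Q$ is integral, and the vector lies in $X$.
\end{proof}

\begin{theorem}\label{thmlattice}
For every $k\geq1$ there are marked lattices $(\Lambda,j)$ of arbitrarily large signature, whose sextic and signature are divisible by $k$, such that projection to $\GL(V)$ gives an isomorphism
$$\Aut(\Lambda,j)\cong\Gamma\times\{\pm1\}.$$
\end{theorem}
\begin{proof}
Write $S=I\oplus J$, where $I$ is the part of positive weight and $J$ the part of negative weight. Note that $v\in I$. Put $n_0=2k\ell$. Both $I$ and $J$ are isotropic for $\Phi_0$, so $s\mapsto\bar s=n_0\Phi_0(s\,\cdot\,)$ embeds $J$ in $I^*$ with finite cokernel $C$. Let $n$ be the order of $C$, and let $F$ be the image of $\Gamma$ in $\Aut(C)$.

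Put $n_1=2kn$ and $\Psi=n_0\Phi_0+n_1\Phi_1$, and give $S$ the form $s\cdot s'=\Psi(ss')$. By weights, $I$ is isotropic, and $s\in J$ pairs with $I$ by $\bar s$. In particular this form is nondegenerate.

\emph{Step 1: a unimodular overlattice of $S$.} Give $\Lambda_+=I^*\oplus I$ the form
$$(\eta,\zeta)\cdot(\eta',\zeta')=\eta(\zeta')+\eta'(\zeta)+\eta(v)\eta'(v).$$
It is unimodular of signature zero, and $v\in I$ is characteristic. For $s\in J$ define $\theta(s)\in I_\Q$ by
$$\bar s'(\theta(s))=\tfrac12\big(\Psi(ss')-\bar s(v)\,\bar s'(v)\big),\qquad s'\in J.$$
Here $\frac12\Psi(ss')$ is divisible by $n$ and $\bar s(v)$ is even, so $\theta(s)\in I$. The identity of $I$ and the map $s\mapsto(\bar s,\theta(s))$ on $J$ form a $\wG$-equivariant isometric embedding. We use it to identify $S$ with $\bar J\oplus I\subset\Lambda_+$.

\emph{Step 2: making $S$ primitive.} Take $\LG$ and $X$ from Lemma \ref{graph}, with $\rho$ the rank of $I$. The abelian group $C$ embeds in $(\Z/n)^\rho$, so the $F$-module $C$ embeds in $(\Z/n)[F]^\rho$. We obtain a $\Gamma$-equivariant map
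$$\phi\colon I^*\longrightarrow\tfrac1nX/X$$
with kernel $\bar J$. Choose a homomorphism $\psi\colon I^*\to\frac1nX$ lifting $\phi$, and let $\psi^\dagger\colon(\LG)_\Q\to I_\Q$ be its adjoint. The Eichler transformation
$$(\eta,\zeta,u)\longmapsto\big(\eta,\ \zeta-\psi^\dagger u-\tfrac12\psi^\dagger\psi\eta,\ u+\psi\eta\big)$$
is an isometry of $(\Lambda_+\oplus\LG)_\Q$ which fixes $I$. Let $\Lambda$ be the image of $\Lambda_+\oplus\LG$. It is unimodular, $v$ is characteristic, and its signature is the rank of $\LG$. Inner products in $\frac1nX$ are even integers, so $\frac12\psi^\dagger\psi\eta\in I$, and
\begin{equation}\label{Lambda}
\Lambda=\{(\eta,\zeta,u)\ :\ \eta\in I^*,\ \ u-\psi\eta\in\LG,\ \ \zeta+\psi^\dagger u\in I\}.
\end{equation}
These conditions do not change if we add to $\psi$ a map $I^*\to X$. Hence $\Lambda$ depends only on $\phi$, and is $\Gamma$-invariant.

Since $X$ is primitive, \eqref{Lambda} shows that $\Lambda\cap S_\Q=S$. It also shows that $n\LG\subset\Lambda$, and that the last projection maps $\Lambda\cap I^\perp$ onto $\LG$.

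\emph{Step 3: the marking.} Let $\lambda\colon S\to\Z$ be the coefficient of $e=x_1^3$, and let $\lambda^*\in S_\Q$ satisfy $\lambda^*\cdot s=\lambda(s)$ for all $s$. The vector $y=y_1^3/6n_0$ pairs with $I$ as $\lambda$ does, so $\lambda^*=y+\zeta$ with $\zeta\in I_\Q$. From $\lambda(y)=0$ we get $y\cdot\zeta=-y\cdot y$, and so
$$\lambda^*\cdot\lambda^*=-y\cdot y=n_1/(6n_0)^2>0.$$
Therefore the orthogonal complement of $\ker\lambda$ in $\Lambda_\Q$, which is
$$\Pi=\Q\lambda^*\oplus(\LG)_\Q,$$
is positive definite, and $O(\Lambda\cap\Pi)$ is finite. Write $e=e_0+e_1$ with $e_0\in(\ker\lambda)_\Q$ and $e_1\in\Q\lambda^*$. Both components are fixed by $\wG$.

Let $d$ be the determinant of $S$. A lattice is not covered by finitely many proper affine subspaces. So we can choose $w\in2knd\,\LG^F$ such that
\begin{equation}\label{generic}
h\in O(\Lambda\cap\Pi),\ \ h(e_1+w)=e_1+w\quad\Longrightarrow\quad h\text{ fixes }e_1\text{ and all of }\LG^F.
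\end{equation}
Define $j(s)=s+\lambda(s)w$. Then $j(s)\cdot j(s')=\Phi(ss')$ with $\Phi=\Psi+(w\cdot w)\Phi_2$, which is divisible by $k$. Since $w\in2d\Lambda$, the vector $j(v)$ is characteristic.

To see that $j$ is a split injection, suppose that $j(s)\in q\Lambda$ for a prime $q$. If $q$ divides $d$, then $s\in q\Lambda$, and so $s\in qS$. If it does not, we note that $s\cdot s'=j(s)\cdot s'$ is divisible by $q$ for every $s'\in S$, and again $s\in qS$.

\emph{Step 4: the automorphisms.} The group $\Gamma$ fixes $\lambda$ and $w$, so $\Gamma\times\{\pm1\}$ is a subgroup of $\Aut(\Lambda,j)$. Conversely, let $(g,h)\in\Aut(\Lambda,j)$. By Lemma \ref{stab} we may assume that $g\in\wG$. Then $h$ agrees with $g$ on $\ker\lambda$, so it preserves $\Pi$ and fixes $e_0$. It fixes $j(e)=e+w$, and hence $e_1+w$. By \eqref{generic}, $h$ fixes $\LG^F$ and agrees with $g$ on all of $S_\Q$.

In particular $h$ preserves $I$ and $S^\perp=(\LG)_\Q$, so it preserves $\LG$. By Lemma \ref{graph} it acts there as an element of $F$. After composing with an element of $\Gamma$, we may assume that $h$ is the identity on $\LG$. Then \eqref{Lambda} gives $\phi(g\eta)=\phi(\eta)$ for all $\eta$, so $g$ acts trivially on $C$. As $\bar J\subset\ell I^*$, it acts trivially on $I/\ell I$, which contains $x_1^2R_1^*/\ell$. Thus $g\in\Gamma$. Its image in $F$ is trivial, so $h$ is the isometry of $\Lambda$ defined by $g$.
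\end{proof}

\section{From Steenrod operations to bordism groups}\label{bordism}

Let $T$ be the torus with $H^2(BT)=V$, so that $H^*(BT)=\Sym V$. Write $L(z)$ for the complex line bundle with first Chern class $z$, and put
$$\xi=\bigoplus_{i=1}^{32}\big(L(x_i)^{\oplus a_i}\oplus L(y_i)^{\oplus12i}\big).$$
Then $p_1(\xi)=p$.

\begin{definition}
A $\xi$-manifold is an oriented manifold $N$ with a map $x\colon N\to BT$ and a string structure on $\nu_N-x^*\xi$, where $\nu_N$ is the stable normal bundle.
\end{definition}

The classes $w_1,\dots,w_6$ of $\nu_N$ are pulled back from those of $\xi$, which do not involve the $y_i$. We take for $v$ a cubic form in the $x_i$ such that $x^*v$ reduces to the Wu class $v_6(N)$ for every $\xi$-manifold $N$.

Let $Z$ be the Thom spectrum of $\xi$, with Thom class $U$ in degree $0$, and let $E=Z\wedge\MS$. Then $E_n(X)$ is the bordism group of closed $\xi$-manifolds with a map to $X$. We write $E_n$ when $X$ is a point. A class $\alpha=[N,x]\in E_{12}$ has a signature, and a sextic $\Phi_\alpha(f)=\langle x^*f,[N]\rangle$.

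The group $\GL(V_1)$ acts on $E_n$, since $\xi$ comes from the other factor of $BT$. Complex conjugation $c\colon BT\to BT$ is covered by a real automorphism of $\xi$. This preserves the orientation because the complex rank of $\xi$ is even. So $c$ also acts on $E_n$, sending $(N,x)$ to $(N,c\circ x)$.

We use the following facts. The map $\MS\to\tmf$ is $15$-connected \cite{Hill}. We have $H^*(\tmf;\F_2)=\mathcal A/\!/\mathcal A(2)$, where $\mathcal A$ is the mod $2$ Steenrod algebra \cite{Mat}. The group $\MS_7$ is zero, and $\MS_{12}\otimes\Q=\Q$ is detected by the signature. After inverting $2$, the nonzero groups $\MS_q$ with $q\leq14$ are free of rank one for $q=0,8,12$, and are $\Z/3$ for $q=3,10,13$. The latter are generated by the images of $\alpha_1$, $\beta_1$ and $\alpha_1\beta_1$ \cite{BR}.

\begin{lemma}\label{coeff}
We have $E_{13}=0$. There is an element $\tau\in E_{12}$ of order $3$ which is fixed by $\GL(V_1)$ and satisfies $c(\tau)=-\tau$.
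\end{lemma}
\begin{proof}
The groups $E_n$ are finitely generated, so we can work one prime at a time. At primes $\geq5$ the Atiyah--Hirzebruch spectral sequence is zero in total degree $13$.

\emph{The prime $2$.} As $H^*(Z;\F_2)$ is evenly graded, it is a module over the quotient Hopf algebra $\mathcal P=\mathcal A(2)/\!/\mathcal E$, where $\mathcal E$ is the exterior algebra on the Milnor primitives $Q_0,Q_1,Q_2$. The algebra $\mathcal P$ is generated by $Sq^2$ and $Sq^4$. It is self-injective, and its socle is spanned by $Sq^4Sq^4Sq^4$.

Consider the Thom spectrum of four of the summands $L(x_i)^{\oplus a_i}$, over the corresponding four copies of $\mathbb{CP}^\infty$. Since $a_i\equiv1\pmod4$, its cohomology is, as a $\mathcal P$-module, a shift of the ideal generated by $u=t_1t_2t_3t_4$ in $\F_2[t_1,\dots,t_4]$, with $\deg t_i=2$. There
$$Sq^4Sq^4Sq^4u=Sq^{10}Sq^2u=(Sq^2u)^2\neq0.$$
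So the Thom class generates a free summand, with a complement in degrees $\geq2$.

The tensor product of a free $\mathcal P$-module with any module is free, and $H^*(Z;\F_2)$ has eight tensor factors of the kind just described. Hence it is the sum of a free $\mathcal P$-module on generators of even degree and a module concentrated in degrees $\geq16$. The Adams spectral sequence of $Z\wedge\tmf$ begins with $\operatorname{Ext}_{\mathcal A(2)}(H^*(Z;\F_2),\F_2)$. Each copy of $\mathcal P$ contributes an even shift of
$$\operatorname{Ext}_{\mathcal E}(\F_2,\F_2)=\F_2[v_0,v_1,v_2],$$
which lies in even stems. The remaining module contributes in stems $\geq16$. So $E_{13}$ vanishes at $2$.

\emph{The prime $3$.} Let $P$ be the first Steenrod power, acting on $H^*=H^*(Z;\F_3)$. Let $J_r(d)$ be the Jordan block of length $r$ for $P$ generated in degree $d$. The blocks of length $3$ are the free modules over $\F_3[P]/P^3$.

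The module $H^*$ is a tensor product, with one factor for each basis element $z$ of $V$. If $a$ is the multiplicity of $L(z)$ in $\xi$, then $P(z^iU)=(a+i)z^{i+2}U$ in that factor. Up to free summands, the factor is therefore
$$J_2(0)\ \text{ if }a\equiv1,\qquad J_1(2)\ \text{ if }a\equiv2,\qquad J_1(0)\oplus J_2(2)\ \text{ if }a\equiv0\pmod3.$$
The first two cases occur once each, for $x_1$ and $x_2$. Moreover,
$$J_2(d)\otimes J_2(d')=J_3(d+d')\oplus J_1(d+d'+4).$$
So the non-free blocks of $H^*$ are of the form $J_2(8i+2)$ or $J_1(8i+8)$, with $i\geq0$. None of them ends in degree $10$, and hence
\begin{equation}\label{exactP}
\ker(P\colon H^{10}\to H^{14})=PP(H^2).
\end{equation}
Direct computation also gives
\begin{equation}\label{PU}
P(U)=(x_1^2+2x_2^2)U\neq0,\qquad PP(x_2U)=P(x_1^2x_2U)=0.
\end{equation}

In the $3$-local Atiyah--Hirzebruch spectral sequence $H_i(Z;\MS_q)\Rightarrow E_{i+q}$, the only nonzero terms of total degree $13$ are at $(i,q)=(10,3)$ and $(0,13)$. Recall that $P$ detects $\alpha_1$ and that $\beta_1=\pm\langle\alpha_1,\alpha_1,\alpha_1\rangle$ \cite{Toda}. Writing $P_*$ for the dual of $P$, this gives, up to sign, the differentials
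\begin{gather*}
d^4=P_*\colon(14,0)\to(10,3),\qquad d^4=P_*\colon(4,10)\to(0,13),\\
d^8=P_*P_*\colon(10,3)\to(2,10).
\end{gather*}
They hold in the spectral sequence for the stable homotopy of $Z$, and so in ours by naturality. By \eqref{PU} the second one is onto. By \eqref{exactP} the third is injective on the cokernel of the first. So $E_{13}$ vanishes at $3$.

Finally, $\pi_2(Z)$ and $H_2(Z)$ agree at $3$. Let $\chi$ be the element which takes the value $1$ on $x_2U$, and $0$ on $V_1U$ and on the other basis elements of $V_0U$. Put $\tau=\chi\beta_1\in E_{12}$. It is detected at $(2,10)$ by $\chi$ modulo $3$, which by \eqref{PU} is not in the image of $P_*P_*$. No other differential reaches this term, so $\tau$ has order $3$. The class $\chi$ is fixed by $\GL(V_1)$, and $c(\chi)=-\chi$.
\end{proof}

\begin{lemma}\label{EM}
Let $L$ be a finitely generated free abelian group and let $K=K(L,6)$. Then $E_{13}(K)=0$. A class $[N,x,z]\in E_{12}(K)$ is determined by $[N,x]\in E_{12}$ and by the numbers
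$$\langle(x,z)^*(\omega\omega'),[N]\rangle,\qquad\omega,\omega'\in H^6(BT\times K).$$
\end{lemma}
\begin{proof}
Write $K_n=K(L,n)$. The cofibre of the Hopf construction $\Sigma K_n\wedge K_n\to\Sigma K_n$ is the projective plane of $K_n$, which has a $(3n+2)$-connected map to $K_{n+1}$ \cite{St}. For $i\leq3n$ we thus have an exact sequence
$$\widetilde E_i(K_n\wedge K_n)\xrightarrow{\ \mathsf h\ }\widetilde E_i(K_n)\xrightarrow{\ \mathsf s\ }\widetilde E_{i+1}(K_{n+1}).$$
The first group is zero for $i<2n$, and is $L\otimes L$ for $i=2n$. The colimit of the groups $\widetilde E_{n+d}(K_n)$ along $\mathsf s$ is $H_d(E;L)$. This is $H_d(BT;L)$ for $d\leq7$, since $\BS$ is $7$-connected.

Cup products define a map $\kappa\colon\widetilde E_{2n}(K_n)\to L\otimes L$, which vanishes on the image of $\mathsf s$. The class $\mathsf h(a\otimes b)$ comes from the map $a+b\colon S^n\times S^n\to K_n$, so
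$$\kappa\mathsf h(a\otimes b)=\pm\big(a\otimes b+(-1)^nb\otimes a\big).$$

Suppose that all the numbers of a class in $\widetilde E_{12}(K_6)$ vanish. Its image in $H_6(BT;L)$ is then zero, and $\widetilde E_{13}(K_7)$ injects into this group. So the class lies in $\mathsf h(L\otimes L)$. For $n=6$ the map $\mathsf h$ is symmetric, so it factors through $\Sym^2L$, on which $\kappa\mathsf h$ is injective. Hence the class is zero.

Next, $\widetilde E_{15}(K_8)$ injects into $H_7(BT;L)=0$, so $\widetilde E_{14}(K_7)=\mathsf h(L\otimes L)$. We have $E_1=0$ because $Sq^2U\neq0$, and $H_{13}(K_6\wedge K_6)=0$ because $H_7(K_6)=0$. Therefore $\widetilde E_{13}(K_6\wedge K_6)=0$, and $\widetilde E_{13}(K_6)$ injects into the kernel of $\kappa$ on $\widetilde E_{14}(K_7)$.

This kernel is the image of the symmetric tensors, so it is generated by the classes $\mathsf h(a\otimes a)$. The map $a\colon S^7\to K_7$ commutes up to homotopy with multiplication, when $S^7$ carries the Cayley product. Hence $\mathsf h(a\otimes a)$ is the image under $a$ of the Hopf class $\sigma\in\pi_7^s$. It vanishes because the unit of $E$ factors through $\MS$ and $\MS_7=0$. So $\widetilde E_{13}(K)=0$, and we conclude by Lemma \ref{coeff}.
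\end{proof}

\begin{lemma}\label{class}
There is $k\geq1$ with the following property. Let $\Phi\colon\Sym^6V\to k\Z$ be $\Gamma$-invariant and let $\varsigma\in k\Z$. Then there is $\alpha\in E_{12}$ with sextic $\Phi$ and signature $\varsigma$ which is fixed by $\Gamma$ and is not fixed by $c$.
\end{lemma}
\begin{proof}
The subspace $H_{12}(Z;\Q)\oplus(\MS_{12}\otimes\Q)$ of $E_{12}\otimes\Q$ is stable under $\Gamma$ and $c$. The sextic and the signature map it isomorphically and equivariantly onto $\Hom(\Sym^6V,\Q)\oplus\Q$, on which $c$ acts trivially. Choose $k_1$ so that the preimage of every integral pair divisible by $k_1$ lifts to $E_{12}$. Let $t$ be the order of the torsion subgroup of $E_{12}$, and put $k=tk_1$.

Let $\gamma\in E_{12}$ lift the preimage of $(\Phi/t,\varsigma/t)$. It is fixed by $\Gamma$ and $c$ modulo torsion, so $t\gamma$ is fixed by both. Take $\alpha=t\gamma+\tau$, with $\tau$ as in Lemma \ref{coeff}.
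\end{proof}

\section{From unimodular lattices to manifolds}\label{manifolds}

\begin{definition}
A closed $12$-dimensional $\xi$-manifold $M$ is tight if $x\colon M\to BT$ is $6$-connected.
\end{definition}

Let $M$ be tight. It is simply connected, $\pi_5(M)=0$, and $H^i(M)=H^i(BT)$ for $i\leq5$. By duality its cohomology is torsion-free and concentrated in even degrees. The map $x^*\colon S\to H^6(M)$ makes $H^6(M)$ a marked lattice. By the relative Hurewicz theorem, every class in the kernel of $x_*\colon H_6(M)\to H_6(BT)$ is spherical. Since $H^1(M;\Z/2)$ and $H^3(M)$ vanish, the string structure is unique. So the class $[M,x]\in E_{12}$ depends only on the oriented manifold and on the map $x^*\colon V\to H^2(M)$.

We recall three facts from surgery theory. Let $W_g^{2m}$ be the connected sum of $g$ copies of $S^m\times S^m$, and let $W_{g,1}^{2m}$ be the complement of an open disc in it.

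\begin{enumerate}
\item[(S1)] Let $N$ be a $\xi$-manifold of dimension $12$, $13$ or $14$, with a map $z$ to $K=K(L,6)$; we allow $L=0$. Surgeries in the interior make $(x,z)\colon N\to BT\times K$ a $\lfloor\dim N/2\rfloor$-connected map, within the same bordism class relative to the boundary \cite[Section 3]{Kr99}.
\item[(S2)] Let $N$ be simply connected of dimension $2m$, with $m=6$ or $7$. Let $H'\subset H_m(N)$ be a free subgroup of spherical classes on which the intersection form is unimodular, and of signature zero if $m=6$. Then $H'$ is the $m$-th homology of an embedded $W_{g,1}^{2m}$. This follows from the Whitney trick, as in \cite{Wall}. Indeed, $\pi_6(SO(7))=0$, and $\pi_5(SO(6))\cong\Z$ is generated by the tangent bundle of $S^6$. So $H'$ has a hyperbolic basis, represented by embedded spheres with trivial normal bundles.
\item[(S3)] Every isometry of $H_6(W_{g,1}^{12})$ is induced by a diffeomorphism which is the identity near the boundary \cite[Theorem 2]{Kr79}.
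\end{enumerate}

We begin with the existence of manifolds, for which we need a stable form of Witt's theorem.

\begin{lemma}\label{witt}
Let $(\Lambda_0,j_0)$ and $(\Lambda_1,j_1)$ be marked lattices with the same sextic and the same signature. For some $a,b$ there is an isometry $\Lambda_0\oplus H^a\cong\Lambda_1\oplus H^b$ which carries $j_0$ to $j_1$.
\end{lemma}
\begin{proof}
Let $\Theta=\Lambda_0\oplus(-\Lambda_0)\oplus\Lambda_1$ and $j=(j_0,j_0,j_1)$, so that $j(v)$ is characteristic. Let $J_1$ be the diagonal in the first two summands.

In the last two summands, $\Delta=(j_0,j_1)(S)$ is primitive and isotropic, and contains a characteristic vector. So $\Delta^\perp/\Delta$, formed in these two summands, is even and unimodular of signature zero. Hence they have a Lagrangian $J_0$ containing $\Delta$.

For $i=0,1$, the subgroup $J_i\subset\Theta$ is primitive, isotropic and orthogonal to $j(S)$. Moreover $J_i^\perp/J_i=\Lambda_i$, and $j$ induces $j_i$. In particular $J_i\oplus j(S)$ is primitive. We can therefore choose vectors dual to a basis of $J_i$ and orthogonal to $j(S)$. They have even norm, being orthogonal to $j(v)$. After adding elements of $J_i$ to them, they span an isotropic subgroup. Together with $J_i$ they span a sum of hyperbolic planes, whose orthogonal complement contains $j(S)$ and is isometric to $(\Lambda_i,j_i)$.
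\end{proof}

\begin{proposition}\label{exist}
Let $\alpha\in E_{12}$ have the same sextic and signature as a marked lattice $(\Lambda,j)$. Then $\alpha$ is represented by a tight manifold $M$ with $(H^6(M),x^*)\cong(\Lambda,j)$.
\end{proposition}
\begin{proof}
By (S1), $\alpha$ has a tight representative $M_0$. By Lemma \ref{witt}, the marked lattice of some $M_0\#W_a^{12}$ is $\Lambda\oplus H^b$. The summand $H^b$ is orthogonal to $S$, so its Poincar\'e dual consists of spherical classes. By (S2) we have $M_0\#W_a^{12}\cong M\#W_b^{12}$, where $H^6(M)=\Lambda$. The map $x$ is null-homotopic on $W_{b,1}^{12}$ and the obstructions to a string structure lie in degrees $\leq4$, so $M$ is a tight $\xi$-manifold. It represents $\alpha$, because the string structures are unique and the manifolds $W_g^{12}$ bound.
\end{proof}

For a tight manifold $M$, choose a complement of $x^*(S)$ in $H^6(M)$, with dual $L$. It defines a map $z\colon M\to K=K(L,6)$. Put $Y=BT\times K$. The map $(x,z)\colon M\to Y$ is an isomorphism on $H_i$ for $i\leq6$, and $H_7(Y)=0$. So it is $7$-connected.

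\begin{proposition}\label{torelli}
Let $\varphi$ be an orientation-preserving diffeomorphism of a tight manifold $M$ which acts trivially on $H^2(M)$ and $H^6(M)$. Then $\varphi$ is isotopic to the identity.
\end{proposition}
\begin{proof}
Let $M_\varphi$ be the mapping torus. By the Wang sequence, restriction from $M_\varphi$ to $M$ is injective on even-dimensional cohomology, with coefficients in $\Z$ or $\Z/2$. It is also onto in degrees $2$ and $6$. So $x$ and $z$ extend to $M_\varphi$, and the classes $w_2$ and $\frac12p_1$ of $\nu-x^*\xi$ vanish. By Lemma \ref{EM}, $M_\varphi$ bounds a $\xi$-manifold $W^{14}$ with a map to $Y$. By (S1) we may assume that this map is $7$-connected.

View $W$ as a cobordism between two copies $\partial_0$ and $\partial_1$ of $M\times[0,1]$ which is a product along the boundary. The identifications at the four corners are the identity, except for one, which is $\varphi$. The inclusions $\partial_i\to W$ are isomorphisms on homotopy groups up to degree $6$. By duality, $H_*(W,\partial_0)$ and $H_*(W,\partial_1)$ are concentrated in degree $7$, where they are free and dual to each other.

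Since $H_7(M)=0$ and $H_6(M)\to H_6(W)$ is injective, we have $H_7(W)\cong H_7(W,\partial_i)$. So the intersection form on $H_7(W)$ is unimodular. Since $\pi_6(M)\to\pi_6(W)$ is injective, $\pi_7(W)$ maps onto $\pi_7(W,\partial_0)\cong H_7(W)$. By (S2), $H_7(W)$ is carried by an embedded $W_{g,1}^{14}$.

Replace this submanifold by a disc. The result is a simply connected relative $h$-cobordism with the same boundary as $W$. A product structure on it \cite{Mi} restricts on $\partial_1$ to a pseudo-isotopy between $\varphi$ and the identity. By Cerf's theorem \cite{Ce}, $\varphi$ is isotopic to the identity.
\end{proof}

\begin{proposition}\label{realize}
Let $M$ be tight, with marked lattice $(\Lambda,j)$. Let $(g,h)\in\Aut(\Lambda,j)$, and suppose that $g\in\GL(V_1)$ and that $g$ fixes $[M,x]\in E_{12}$. Then some diffeomorphism of $M$ induces $g$ on $H^2(M)$ and $h$ on $H^6(M)$.
\end{proposition}
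\begin{proof}
Let $(x',z')\colon M\to Y$ be the map with $x'^*=x^*\circ g$ on $V$ and $z'^*=h\circ z^*$ on $H^6(K)$. Then $(x',z')^*=h\circ(x,z)^*$ on $H^6(Y)$, so this map is also $7$-connected. By Lemma \ref{EM}, $M_0=(M,x,z)$ and $M_1=(M,x',z')$ are bordant over $Y$. It suffices to find an $h$-cobordism between them with a map to $Y$ extending the given ones.

By (S1) there is a bordism $W^{13}$ whose map to $Y$ is $6$-connected. Both pairs $(W,M_i)$ are $5$-connected, so $W$ has a handle decomposition with handles of index $6$ and $7$ only. Cut it along the middle level, $W=W_0\cup_NW_1$. Each $W_i$ is obtained from $M_i\times[0,1]$ by attaching $6$-handles. These are attached trivially, because $\pi_5(M_i)=0$ and $\pi_5(SO(7))=0$. So $N$ is the connected sum of $M_i$ with copies of $S^6\times S^6$, and in particular it is tight.

Let $B_i\subset H_6(N)$ be spanned by the belt spheres of $W_i$, and let $H'$ be the kernel of $H_6(N)\to H_6(Y)$. We have $B_i\subset H'$ and $B_i^\perp=B_i\oplus H_6(M_i)$, and $H_6(M_i)$ maps isomorphically to $H_6(Y)$. Hence
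$$H'\cap B_i^\perp=B_i,\qquad H'+B_i^\perp=H_6(N).$$
So the intersection pairing identifies $H'/B_i$ with $B_i^*$. This shows that $H'$ is unimodular and that $B_0,B_1$ are Lagrangians in it. Its classes are spherical, so by (S2) it is carried by an embedded $W_{r,1}^{12}\subset N$, for some $r$.

By (S3) there is a diffeomorphism $f$ of $N$, supported in $W_{r,1}^{12}$, such that $f_*(B_0)$ is complementary to $B_1$ in $H'$. It acts trivially on $H^2(N)$, preserves $H'$, and is the identity on the orthogonal complement of $H'$. So it preserves the homotopy class of $N\to Y$. Therefore $W'=W_0\cup_fW_1$ has a map to $Y$ which extends those on $M_0$ and $M_1$.

The boundary map in the handle chain complex of $(W',M_0)$ is the intersection pairing between $f_*(B_0)$ and $B_1$, which is perfect. Thus $W'$ is a simply connected $h$-cobordism, and it is a product \cite{Mi}.
\end{proof}

The proof of the main result is now a matter of assembling the pieces.

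\begin{proof}[Proof of Theorem \ref{thmalgebra}]
Take $k$ from Lemma \ref{class}, and let $(\Lambda,j)$ be given by Theorem \ref{thmlattice}. Its signature is positive and as large as we wish, and its sextic is $\Gamma$-invariant. Lemma \ref{class} and Proposition \ref{exist} give a tight manifold $M$ with marked lattice $(\Lambda,j)$ whose class $\alpha\in E_{12}$ is fixed by $\Gamma$ and not by $c$.

A diffeomorphism of $M$ preserves the orientation, since the signature is not zero. It also preserves $p_1(M)=-p\in\Sym^2V=H^4(M)$. So the action $\varphi\mapsto(\varphi^{-1})^*$ on $H^2(M)$ and $H^6(M)$ defines a homomorphism
$$\pi_0\Diff(M)\longrightarrow\Aut(\Lambda,j)\cong\Gamma\times\{\pm1\}.$$
It is injective by Proposition \ref{torelli}, and its image contains $\Gamma$ by Proposition \ref{realize}. A diffeomorphism acting by $-1$ on $H^2(M)$ would identify $(M,x)$ with $(M,c\circ x)$ and give $c(\alpha)=\alpha$. So the image does not contain $-1$, and it is exactly $\Gamma$.
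\end{proof}

\begin{remark}
The last step uses the smooth structure, through the class $\tau$. We make no claim about the topological mapping class group of $M$, or about its group of self-homotopy equivalences. Nor does Theorem {\rm\ref{main}} list all smooth mapping class groups up to isomorphism: some of them are not residually finite {\rm\cite{KRW}}, and so are not congruence subgroups.
\end{remark}

\end{document}
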